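\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\HH}{\mathbb H}
\newcommand{\R}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ma}{\mathfrak a}
\newcommand{\mb}{\mathfrak b}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title[The sharp $A_2$ exponent for rough singular integrals]{The sharp $A_2$ exponent for maximal rough singular integrals on homogeneous groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $T^\#_{\Omega,0}$ be the maximal singular integral with a bounded, mean zero angular kernel $\Omega$ on a homogeneous group of dimension $n\ge2$. We prove that
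\[
\|T^\#_{\Omega,0}f\|_{L^2(w)}\lesssim\|\Omega\|_\infty[w]_{A_2}^{3/2}\|f\|_{L^2(w)},
\]
and that the exponent $3/2$ is optimal, even for the non-maximal operator. On $\R^n$ this improves the quadratic bound of Hyt\"onen, Roncal and Tapiola and disproves their conjectured linear bound. For $p\neq2$ we improve both the upper and the lower exponent, but a gap remains. For the operators of order $\alpha>0$ on a stratified group of homogeneous dimension $\QQ$, we obtain the Calder\'on--Zygmund bound as soon as $\Omega\in L^q$ with $q\ge1$ and $q>(\QQ-1)/\alpha$.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background}
Let $\HH=\R^n$, $n\ge2$, be a homogeneous group \cite{FS}. Thus the group operations are polynomial, the identity is $0$, and the maps $\lambda\circ x=(\lambda^{a_1}x_1,\dots,\lambda^{a_n}x_n)$, where $1=a_1\le\dots\le a_n$, are automorphisms. Put $\QQ=\sum a_j$ and $\rho(x)=\max|x_j|^{1/a_j}$, and give $\Sigma=\{\rho=1\}$ the measure coming from polar coordinates. A function $\Omega$ on $\Sigma$ is extended to be homogeneous of degree $0$. It has \emph{cancellation of order $m$} if $\int_\Sigma\Omega P=0$ for all polynomials $P$ of homogeneous degree at most $m$. For $0\le\alpha<\QQ$ set
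\[
T^\#_{\Omega,\alpha}f(y)=\sup_{r>0}\Big|\int_{\rho(x^{-1}y)>r}\frac{\Omega(x^{-1}y)}{\rho(x^{-1}y)^{\QQ+\alpha}}f(x)\,dx\Big|,
\]
and let $T_{\Omega,\alpha}$ be the corresponding principal value. For $w\in A_p$ we write $\sigma=w^{1-p'}$ and
\[
\{w\}_{A_p}=[w]_{A_p}^{1/p}\max\big\{[w]_{A_\infty}^{1/p'},[\sigma]_{A_\infty}^{1/p}\big\},\qquad (w)_{A_p}=\max\big\{[w]_{A_\infty},[\sigma]_{A_\infty}\big\},
\]
with the Fujii--Wilson constants of Section~\ref{s:weights}.

Calder\'on--Zygmund operators have norm $O(\{w\}_{A_p})$ on $L^p(w)$, and in particular norm $O([w]_{A_2})$ on $L^2(w)$ \cite{H,HL}. For $\alpha=0$ and merely bounded $\Omega$, weighted boundedness on $\R^n$ goes back to Duoandikoetxea and Rubio de Francia \cite{DR}. The theory on $\HH$ was developed by Tao \cite{Tao} and Sato \cite{Sa}. Hyt\"onen, Roncal and Tapiola \cite{HRT} bounded $T_{\Omega,0}$ on $\R^n$ by $\{w\}_{A_p}(w)_{A_p}$, which gives $[w]_{A_2}^2$, and conjectured that the true dependence on $[w]_{A_2}$ is linear. Chen, Fan and Li \cite[Theorem 1.2]{CFL} proved
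\begin{equation}\label{CFL}
\|T^\#_{\Omega,\alpha}f\|_{L^p(w)}\lesssim\|\Omega\|_{L^q(\Sigma)}\{w\}_{A_p}(w)_{A_p}\|f\|_{L^p_\alpha(w)}
\end{equation}
on $\HH$, for $q>\QQ/\alpha$ ($q=\infty$ if $\alpha=0$), and left its sharpness open. Here $\|f\|_{L^p_\alpha(w)}=\|\mathcal L^{\alpha/2}f\|_{L^p(w)}$, with $\mathcal L$ the positive sub-Laplacian.

We show that \eqref{CFL} can be improved for every $\alpha$ and every $p$. Let
\[
\kappa(p)=\max\Big\{1,\frac1{p-1}\Big\}+\frac12\min\Big\{1,\frac1{p-1}\Big\}.
\]

\begin{theorem}\label{main1}
Let $\Omega\in L^\infty(\Sigma)$ have mean zero. For $1<p<\infty$ and $w\in A_p$,
\[
\|T^\#_{\Omega,0}f\|_{L^p(w)}\le C_{\HH,p}\|\Omega\|_\infty\min\Big\{\{w\}_{A_p}(w)_{A_p}^{1/2},\ [w]_{A_p}^{\kappa(p)}\Big\}\|f\|_{L^p(w)}.
\]
\end{theorem}

\begin{theorem}\label{main2}
There is a two-valued function $\Omega$ on $\Sigma$ of mean zero with the following property. For each $1<p<\infty$ there are weights $w$ with arbitrarily large $[w]_{A_p}$ such that
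\[
\|T_{\Omega,0}\|_{L^p(w)\to L^p(w)}\ge c_{\HH,p}\,[w]_{A_p}^{1+\frac1{p(p-1)}}.
\]
\end{theorem}

At $p=2$ both exponents equal $3/2$. Hence \emph{the sharp $A_2$ exponent is $3/2$}, for $T_{\Omega,0}$ and for $T^\#_{\Omega,0}$, on every $\HH$. For every $p$ the exponent in Theorem~\ref{main2} exceeds the Calder\'on--Zygmund exponent $\max\{1,1/(p-1)\}$. This loss does not occur for operators of positive order.

\begin{theorem}\label{main3}
Let $\HH$ be stratified, $0<\alpha<\QQ$, $q\ge1$ and $q>(\QQ-1)/\alpha$. Let $\Omega\in L^q(\Sigma)$ have cancellation of order $\lfloor\alpha\rfloor$. For $1<p<\infty$, $w\in A_p$ and $f\in C_c^\infty(\HH)$,
\[
\|T^\#_{\Omega,\alpha}f\|_{L^p(w)}\le C_{\HH,\alpha,p,q}\|\Omega\|_{L^q(\Sigma)}\{w\}_{A_p}\|f\|_{L^p_\alpha(w)}.
\]
\end{theorem}

\subsection{Comparisons with previous results}
The bound of \cite{HRT} was extended to maximal truncations on $\R^n$ in \cite{DHL,Le}; for homogeneous groups see also \cite{FL}. Sparse bounds of type $(1,r)$ were proved for $T_{\Omega,0}$ on $\R^n$ in \cite{CCDO}, and recently for $T^\#_{\Omega,0}$ by Wu \cite{Wu}. To our knowledge, the smallest power of $[w]_{A_p}$ known so far was $p'$, obtained for $T_{\Omega,0}$ on $\R^n$ by Li, P\'erez, Rivera-R\'ios and Roncal \cite{LPRR}. All these results give the exponent $2$ at $p=2$. Lerner \cite{Le} showed that $2$ is sharp for the composition $M\circ T_{\Omega,0}$ with the maximal operator.

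\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l|c|c|}
\hline
 & Previously & This paper\\ \hline
$\alpha=0$: sharp $A_2$ exponent & between $1$ and $2$ & $3/2$\\ \hline
$\alpha=0$: upper $A_p$ exponent & $p'$ (on $\R^n$) & $\kappa(p)<p'$\\ \hline
$\alpha=0$: lower $A_p$ exponent & $\max\{1,\frac1{p-1}\}$ & $1+\frac1{p(p-1)}$\\ \hline
$0<\alpha<\QQ$ & $\{w\}_{A_p}(w)_{A_p}$, $q>\frac\QQ\alpha$ & $\{w\}_{A_p}$, $q>\frac{\QQ-1}\alpha$\\ \hline
\end{tabular}
\medskip
\caption{Quantitative weighted bounds}
\end{table}

For $p\ne2$ our two exponents differ, and we do not determine the sharp one.

\subsection{Difficulties and strategy of the proof}
Following \cite{HRT}, we split the operator into pieces indexed by $N=1,2,4,\dots$, where the $N$th piece oscillates about $N$ scales below the size of its kernel. The pieces with $N\lesssim[w]_{A_2}$ are the ones that matter. Calder\'on--Zygmund theory bounds each by $N[w]_{A_2}$, and we must recover a square root of $N$. There are three steps.

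(1) We prove that a rough kernel smooths any function which is spread out at some scale (Lemma~\ref{single}). This is a single-scale relative of the estimates of Seeger \cite{Se} and Tao \cite{Tao}. The idea of exploiting smoothness along dilation orbits is theirs.

(2) We make Calder\'on--Zygmund decompositions of both functions in the bilinear form, as in \cite{CCDO}. Step (1) then leaves only a positive form in which \emph{both} functions are concentrated (Lemma~\ref{corona}).

(3) Concentration uses up generations of stopping cubes, and the $A_\infty$ constants limit the number of generations. Counting them gives the square root (Proposition~\ref{positive}).

For the lower bound we concentrate $w$ and $\sigma$ near two finite sets. The directions joining the two concentration sets have very small measure, so we may take $\Omega=1$ on all of them.

\subsection{Notation and structure of the paper}
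We write $\av f_Q=|Q|^{-1}\int_Qf$, $\av{f,g}=\int fg$ and $f*K(y)=\int f(x)K(x^{-1}y)\,dx$. The transpose of $T$ is $T^*$, and $M$ is the Hardy--Littlewood maximal operator. The constants $c,C>0$ and those implied by $\lesssim$ and $\sim$ never depend on $w$ or $N$. Section~2 contains the tools. Theorems~\ref{main1}, \ref{main2} and \ref{main3} are proved in Sections~3, 4 and 5.

\section{Preliminaries and tools on homogeneous groups}

\subsection{Dyadic cubes and $A_p$ weights}\label{s:weights}
Fix a symmetric, subadditive homogeneous norm $\|x\|\sim\rho(x)$ \cite{HS}. Balls refer to the metric $d(x,y)=\|x^{-1}y\|$, while $|x|$ is the Euclidean norm. On bounded sets,
\begin{equation}\label{metrics}
|x-y|\lesssim\|x^{-1}y\|,\ \|xy^{-1}\|\lesssim|x-y|^{1/a_n}.
\end{equation}

By \cite{HK} there are $\Theta\ge2$ and finitely many dyadic systems $\mathcal D^i$ with the following properties. Each system is a nested sequence of partitions of $\HH$ into cubes, indexed by a level $k\in\mathbb Z$. A cube $Q$ of level $k(Q)=k$ lies between two concentric balls of radii $\sim\Theta^k$. Every ball lies in a cube of comparable diameter from one of the systems. The \emph{depth} of a subcube $R$ in $Q$ is $k(Q)-k(R)$. The operator $E_{Q,j}$ restricts a function to $Q$ and averages it over the cubes of depth $j$. We write $E_j$ when $Q$ is clear.

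Put $[w]_{A_p}=\sup_B\av w_B\av\sigma_B^{p-1}$, with the supremum over balls, and
\[
[w]_{A_\infty}=\max_i\sup_{Q\in\mathcal D^i}\frac1{w(Q)}\int_QM_{\mathcal D^i}(w\one_Q),
\]
where $M_{\mathcal D^i}$ is the dyadic maximal operator. On $\R^n$, with the usual shifted grids, this is dominated by the $A_\infty$ constants used in \cite{HRT} and \cite{CFL}. We recall from \cite{HP,HL} the dyadic estimates
\begin{equation}\label{known}
[w]_{A_\infty}\lesssim[w]_{A_p},\qquad \|M\|_{L^p(w)\to L^p(w)}+\|\mathcal A\|_{L^p(w)\to L^p(w)}\lesssim\{w\}_{A_p}.
\end{equation}
Here $\mathcal Af=\sum_S\av{|f|}_S\one_S$ is any sparse operator, meaning that the cubes $S$ contain disjoint subsets of measure $\gtrsim|S|$. (The proof of \eqref{sparse} below uses only sparseness, so it also gives the last bound in our setting.)

\subsection{Smooth kernels}
For a function $\psi$ let $\psi_k(x)=\Theta^{-k\QQ}\psi(\Theta^{-k}\circ x)$ and $\psi^\#f=\sup_{l\le l'}|\sum_{k=l}^{l'}f*\psi_k|$.

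\begin{lemma}\label{smooth}
Suppose that $\int\psi=0$ and that, for some $0<\gamma<1$ and all $0<\|z\|\le1$,
\begin{equation}\label{molecule}
|\psi(x)|+\frac{|\psi(xz)-\psi(x)|+|\psi(zx)-\psi(x)|}{\|z\|^\gamma}\lesssim(1+\|x\|)^{-\QQ-2\gamma}.
\end{equation}
Then $\|\psi^\#f\|_{L^p(w)}\lesssim\{w\}_{A_p}\|f\|_{L^p(w)}$.
\end{lemma}

\begin{proof}
This is standard. We may restrict $k$ to a finite range. By \eqref{molecule}, $\sum_k|\psi_k(x)|\lesssim\|x\|^{-\QQ}$, and for $\|z\|\le\|x\|/2$,
\[
\sum_k\big(|\psi_k(xz)-\psi_k(x)|+|\psi_k(zx)-\psi_k(x)|\big)\lesssim\|z\|^\gamma\|x\|^{-\QQ-\gamma}.
\]
The Cotlar--Stein lemma shows that $\sum_k\psi_k$ defines a Calder\'on--Zygmund operator. Its partial sums differ from its truncations by $O(Mf)$, so $\psi^\#$ is bounded on $L^2$ by Cotlar's inequality. The family of partial sums is therefore an $\ell^\infty$-valued Calder\'on--Zygmund operator with H\"older kernel. On a space of homogeneous type, the norm of such an operator is pointwise dominated by sparse operators \cite{Lo}. Now use \eqref{known}.
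\end{proof}

\subsection{A single-scale decay estimate}
Let $\mathcal E=\sum a_jx_j\partial_j$ be the generator of the dilations. Let $J_\tau$ be \emph{Euclidean} convolution with a fixed smooth, compactly supported mollifier at scale $\tau$.

\begin{lemma}\label{single}
Fix a ball $B$ centred at $0$. Let $K$ be supported in $B$, with $K$ and its distributional derivative $\mathcal EK$ bounded by $1$. Let $0<\eta\le1$, and let $E$ be the averaging operator of a finite partition of a set $Q\subset B$ into sets of Euclidean diameter $O(\eta)$. Then, for $f\in L^1(Q)$,
\[
\|(I-J_{\eta^5})(f*K)\|_2\lesssim\eta^c\,\|E|f|\|_2.
\]
\end{lemma}

\begin{proof}
Assume $\|E|f|\|_2=1$, so that $\|f\|_1\lesssim1$. Put $u_x(y)=K(x^{-1}y)$ and $U=f*K=\int f(x)u_x\,dx$. The vector field
\[
V_x(y)=\tfrac{d}{d\lambda}\big|_{\lambda=1}\,x\,(\lambda\circ(x^{-1}y))
\]
is polynomial in $(x,y)$, and $V_x\cdot\nabla u_x=(\mathcal EK)(x^{-1}\cdot)$ is bounded.

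For $x=yz^{-1}$, the vector $V_x(y)$ is the image of
\[
\tfrac{d}{d\lambda}\big|_{\lambda=1}z^{-1}(\lambda\circ z)=(a_1z_1,\dots,a_nz_n)+O(|z|^2)
\]
under the differential of left translation by $y$. Hence these vectors span $\R^n$ as $x$ varies, and $x\mapsto\xi\cdot V_x(y)$ is a nonzero polynomial whenever $\xi\ne0$. Its degree is at most some $D=D(\HH)$. By compactness and the sublevel set estimate for polynomials \cite{CW},
\begin{equation}\label{sublevel}
|\{x\in B:|\xi\cdot V_x(y)|\le C\eta|\xi|\}|\lesssim\eta^{1/D},
\end{equation}
uniformly for $\xi\neq0$ and bounded $y$.

Take a smooth partition of unity $\{\zeta_\nu\}$ adapted to Euclidean cubes of side $\eta^2$ and centres $y_\nu$. Only $O(\eta^{-2n})$ indices matter. For $u=\zeta_\nu u_x$ we have
\[
V_x(y_\nu)\cdot\nabla u=\operatorname{div}v_1+v_2,\qquad v_1=(V_x(y_\nu)-V_x)u,\quad v_2=\operatorname{div}(V_xu),
\]
where $\|v_1\|_2\lesssim\eta^{n+2}$ and $\|v_2\|_2\lesssim\eta^{n-2}$. Let $Z_\xi=\{x\in Q:|\xi\cdot V_x(y_\nu)|\le\eta|\xi|\}$. If $|\xi|\ge\eta^{-4}$ and $x\notin Z_\xi$, the Euclidean Fourier transforms satisfy $|\hat u(\xi)|\lesssim\eta^{-1}|\hat v_1(\xi)|+\eta^3|\hat v_2(\xi)|$. By Minkowski's inequality,
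\[
\Big\|\int_{Q\setminus Z_\xi}f(x)\widehat{\zeta_\nu u_x}(\xi)\,dx\Big\|_{L^2(|\xi|\ge\eta^{-4})}\lesssim\eta^{n+1}.
\]
The cells of the partition which meet $Z_\xi$ lie in a set of the form \eqref{sublevel}, so $\int_{Z_\xi}|f|\lesssim\eta^{1/(2D)}$. By Cauchy--Schwarz in $x$ and Plancherel's theorem,
\[
\int\Big|\int_{Z_\xi}f(x)\widehat{\zeta_\nu u_x}(\xi)\,dx\Big|^2d\xi\lesssim\eta^{1/(2D)}\int|f(x)|\,\|\zeta_\nu u_x\|_2^2\,dx\lesssim\eta^{2n+1/(2D)}.
\]
For $|\xi|\le\eta^{-4}$ the symbol of $I-J_{\eta^5}$ is $O(\eta)$, and $\|\zeta_\nu U\|_2\lesssim\eta^n$. Altogether $\|(I-J_{\eta^5})(\zeta_\nu U)\|_2^2\lesssim\eta^{2n+1/(2D)}$. The supports of these functions have bounded overlap, so summing over $\nu$ proves the lemma.
\end{proof}

\subsection{Decomposition into dyadic operators}
From now until the end of Section~3, $\|\Omega\|_\infty=1$, $\int_\Sigma\Omega=0$, and $N$ runs over $1,2,4,\dots$.

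\begin{proposition}\label{model}
There are $\psi\in C_c^\infty$ with $\int\psi=0$ and operators $T_Q$, with kernels supported in $Q\times Q$, such that for $f\in L^p(w)$
\begin{equation}\label{reduction}
T^\#_{\Omega,0}f\lesssim Mf+\psi^\#f+\sum_i\sup_{l\le l'}\Big|\sum_{Q\in\mathcal D^i,\ l\le k(Q)\le l'}T_Qf\Big|.
\end{equation}
Moreover $\av{T_Qf,g}=\sum_N\av{T_Q^Nf,g}$ for $f,g\in L^1(Q)$, where, for some $c_0>0$:
\begin{enumerate}
\item[(a)] the kernel of $T^N_Q$ is bounded by $C|Q|^{-1}\one_{Q\times Q}$;
\item[(b)] $T_Q^N=(E_N-E_0)T_Q^N(E_N-E_0)$;
\item[(c)] $\|T_Q^Nf\|_2+\|(T_Q^N)^*f\|_2\lesssim2^{-c_0j}\|E_j|f|\|_2$ for $0\le j\le N$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $\varphi\in C_c^\infty(0,\infty)$ with $\sum_k\varphi(\Theta^{-k}t)=1$, and let $K_k=\varphi(\Theta^{-k}\rho)\Omega\rho^{-\QQ}$. Then
\[
T^\#_{\Omega,0}f\lesssim Mf+\sup_{l\le l'}\Big|\sum_{k=l}^{l'}f*K_k\Big|.
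\]
Fix $\phi\in C_c^\infty$ with $\int\phi=1$, and put $\psi=\phi*K_0$. Let $\{\chi_{0,\nu}\}_\nu$ be a partition of unity on boundedly overlapping unit balls, whose members are uniformly smooth after left translation to the origin. Let $\chi_{k,\nu}=\chi_{0,\nu}(\Theta^{-k}\circ\cdot)$. Then
\[
f*K_k=f*\psi_k+\sum_\nu\big(\chi_{k,\nu}(f-f*\phi_k)\big)*K_k.
\]
Each summand has a kernel of size $O(\Theta^{-k\QQ})$, with integral zero in each variable. This kernel is supported in $Q\times Q$ for a cube $Q$ of level $k+k_1$ in one of the systems, where $k_1$ is a constant. Assign the summand to one such cube. Let $T_Q$ be the sum of the $O(1)$ operators assigned to $Q$. This gives \eqref{reduction}. Set
\[
T_Q^N=E_NT_QE_N-E_{N'}T_QE_{N'},\qquad N'=\lfloor N/2\rfloor.
\]
Since $E_0T_Q=T_QE_0=0$, the series telescopes to $T_Q$, and (a) and (b) hold.

As $\|E_j|f|\|_2$ increases with $j$, it suffices to prove (c) for $j\le N'$ and then halve $c_0$. Consider one summand, translated and dilated to unit scale at the origin. Its kernel is
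\[
\chi(x)K_0(x^{-1}y)-\int\phi(x^{-1}yv^{-1})\chi(yv^{-1})K_0(v)\,dv,
\]
and the integral is smooth in $(x,y)$. Put $\eta=\Theta^{-j/(10(n+1))}$ and write the summand as $T'+T''$, where $T''f=(I-J_{\eta^5})((\chi f)*K_0)$.

The function $\mathcal EK_0$ is bounded because $\Omega$ is homogeneous. Lemma~\ref{single} and \eqref{metrics} give $\|T''f\|_2\lesssim\eta^c\|E_j|f|\|_2$. This bound survives composition on both sides with $E_N$ or $E_{N'}$. The kernel of $T'$ is Lipschitz in $(x,y)$ with constant $O(\eta^{-5(n+1)})=O(\Theta^{j/2})$, because a change of variables puts both $x$ and $y$ inside the mollifier. Its contribution to $T_Q^N$ thus has a kernel of size $O(\Theta^{j/2-N'})=O(\Theta^{-j/2})$. This proves (c) for $T_Q^N$.

The rough part of the transpose is $g\mapsto\chi\cdot(g*\tilde K_0)$, with $\tilde K_0(z)=K_0(z^{-1})$. Inversion commutes with dilations, so the same argument applies to it.
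\end{proof}

\section{Weighted upper bound}

\subsection{Reduction of Theorem \ref{main1}}
Write $A=[w]_{A_p}$, and let $\ma,\mb\ge2$ be any numbers with $\ma\ge[\sigma]_{A_\infty}$ and $\mb\ge[w]_{A_\infty}$. By \eqref{known} and Lemma~\ref{smooth}, only the last term of \eqref{reduction} needs attention. Fix one dyadic system. By monotone convergence we may keep finitely many levels and set the other $T_Q$ equal to zero. By locality we may work inside one cube $Q_0$ of the top level. A two-sided truncation is a difference of two one-sided ones. By duality, it therefore suffices to bound
\begin{equation}\label{form}
\sum_N\Big|\sum_{Q\subset Q_0}\av{T_Q^Nf,g_Q}\Big|,\qquad g_Q=g\one_{\{y\in Q:\ l(y)\le k(Q)\}},
\end{equation}
where $l$ is a measurable integer-valued function and $\|f\|_{L^p(w)}=\|g\|_{L^{p'}(\sigma)}=1$.

Fix $1<u<\min\{p,p'\}$ and put
\[
\Phi_Q=\Big(\frac1{\sigma(Q)}\int_Q|f/\sigma|^u\sigma\Big)^{1/u},\qquad
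\Gamma_Q=\Big(\frac1{w(Q)}\int_Q|g/w|^uw\Big)^{1/u}.
\]
We build a family $\cS$ of \emph{stopping cubes}, starting from $Q_0$. The \emph{successors} of $S\in\cS$ are the maximal cubes $L\subset S$ on which one of the four functions $\sigma$, $w$, $|f/\sigma|^u\sigma$, $|g/w|^uw$ has average more than $8$ times its average on $S$. They cover at most half of $S$. Hence, for every cube $R$,
\begin{equation}\label{packing}
\sum_{S\subset R}|S|\le2|R|,\qquad\sum_{S\subset R}\sigma(S)\le2\ma\,\sigma(R),\qquad\sum_{S\subset R}w(S)\le2\mb\,w(R).
\end{equation}
The letter $S$ always denotes a member of $\cS$. Let $\pi Q$ be the smallest stopping cube containing $Q$, and let $\cC(S)=\{Q:\pi Q=S\}$. On cubes of $\cC(S)$ and on successors of $S$, the four averages are at most $C_1$ times those on $S$, with $C_1=C_1(\HH)$. The same holds for $\Phi_Q\av\sigma_Q$ and $\Gamma_Q\av w_Q$. These are geometric means of such averages, and they dominate $\av{|f|}_Q$ and $\av{|g|}_Q$ respectively. Fix $0<\eps\le1$ with $C_1^{\eps}\le2^{c_0/4}$.

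Next we choose two families of principal cubes; compare the parallel stopping argument in \cite{H2}. The family $\mathcal F\subset\cS$ is generated from $Q_0$ by passing from $F$ to the maximal $S\subset F$ with $\Phi_S>2\Phi_F$. The family $\mathcal G\subset\cS$ is defined in the same way from $\Gamma$. Doob's inequality on $L^{p/u}(\sigma)$ and $L^{p'/u}(w)$ gives
\begin{equation}\label{principal}
\sum_{F\in\mathcal F}\Phi_F^p\,\sigma(F)\lesssim1,\qquad\sum_{G\in\mathcal G}\Gamma_G^{p'}w(G)\lesssim1.
\end{equation}
Let $F(Q)$ and $G(Q)$ be the smallest members of these families containing $Q$. Put
\[
f_S=\Phi_{F(S)}\av\sigma_S,\qquad g_S^{\circ}=\Gamma_{G(S)}\av w_S,\qquad m_S=f_S\,g_S^\circ\,|S|.
\]
Cubes with $m_S=0$ contribute nothing and will be ignored.

For $R\in\cS$ let $n_R=\sum_{S\subsetneq R}\one_S$. By \eqref{packing}, the set $\{n_R\ge\lceil4\ma\rceil\}$ has $\sigma$-measure at most $\sigma(R)/2$. It is a disjoint union of stopping cubes, so iteration gives $\sigma(\{n_R\ge j\})\lesssim e^{-cj/\ma}\sigma(R)$ for $j\ge1$. The same holds for $w$ with $\mb$. By H\"older's inequality,
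\begin{equation}\label{budget}
\int|f|\,n_R\lesssim\ma\,\Phi_R\,\sigma(R),\qquad\int|g|\,n_R\lesssim\mb\,\Gamma_R\,w(R).
\end{equation}
On a successor $L$ of $S$ we have $n_S=n_L+1$. In the same way, for $s\ge1$,
\begin{equation}\label{tails}
\int_{L\cap\{n_S>\eps s\}}|f|\lesssim e^{-cs/\ma}f_S|L|,\qquad\int_{L\cap\{n_S>\eps s\}}|g|\lesssim e^{-cs/\mb}g_S^\circ|L|.
\end{equation}

By \emph{symmetry} we mean the exchange of $(f,\sigma,p,\mathcal F,\ma)$ with $(g,w,p',\mathcal G,\mb)$. It replaces $A$ by $A^{p'-1}$ and so preserves $A^{1/p}$.

\subsection{Domination by a positive form}
Fix $N$. For $Q\in\cC(S)$ and $1\le s\le N$, let $X_{Q,s}$ be the union of the successors of $S$ which have depth $s$ in $Q$. Let $h_Q(x)$ be the number of stopping cubes which contain $x$ and have depth between $1$ and $N$ in $Q$. Thus $h_Q\le n_S$, and $\sum_{Q\in\cC(S)}|X_{Q,s}|\le|S|$ for each $s$. Define
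\[
I_S=\sum_{Q\in\cC(S)}\av{T_Q^Nf,g_Q},\qquad
\Lambda_S(f,g)=\sum_{Q\in\cC(S)}\sum_{s=1}^N\frac1{|Q|}\int_{X_{Q,s}\cap\{h_Q>\eps N\}}|f|\int_{\{h_Q>\eps s\}}|g|.
\]

\begin{lemma}\label{corona}
For every $S\in\cS$,
\begin{align}
|I_S|&\lesssim Ne^{-cN/(\ma+\mb)}m_S,\label{largeN}\\
|I_S|&\lesssim\log(2N)\,m_S+\Lambda_S(f,g)+\Lambda_S(g,f).\label{smallN}
\end{align}
\end{lemma}

\begin{proof}
Divide $f$ and $g$ by $f_S$ and $g_S^\circ$, and write $T=T_Q^N$. All sums in $Q$ run over $\cC(S)$. For a function $v$ on $S$, let $\bar v$ be obtained by averaging $v$ over each successor of $S$ and leaving it unchanged elsewhere. Then
\begin{equation}\label{bar}
\overline{|f|}\lesssim1,\qquad\overline{|g|}\lesssim1.
\end{equation}
Suppressing $Q$, put $X_s=X_{Q,s}$, $\beta_s=(f-\bar f)\one_{X_s}$ and $\beta_t'=(g_Q-\overline{g_Q})\one_{X_t}$. By (b),
\begin{equation}\label{expand}
\av{Tf,g_Q}=\Big\langle T\Big(\bar f+\sum_{s=1}^N\beta_s\Big),\ \overline{g_Q}+\sum_{t=1}^N\beta_t'\Big\rangle.
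\end{equation}

\textbf{Step 1: a crude bound.} We have $\|\beta_s\|_1+\|\beta_s'\|_1\lesssim|X_s|$. By (a), any collection of terms in \eqref{expand} with one fixed $s$, or one fixed $t$, contributes $O(|S|)$ to $I_S$.

Suppose that $v_Q=(E_N-E_0)v_Q$. These functions are martingale differences along each residue class of levels modulo $N$. Doob's inequality shows that $v^*=\sup_l|\sum_{k(Q)\ge l}v_Q|$ satisfies
\begin{equation}\label{doob}
\|v^*\|_2^2\lesssim N\sum_Q\|v_Q\|_2^2.
\end{equation}
Since $|\sum_{k(Q)\ge l}\overline{v_Q}|\le\overline{v^*}$ for every $l$, we also have
\begin{equation}\label{good}
\Big|\sum_Q\av{v_Q,\overline{g_Q}}\Big|=\Big|\sum_Q\av{\overline{v_Q},g_Q}\Big|\le\av{v^*,\overline{|g|}}\lesssim|S|^{1/2}\|v^*\|_2.
\end{equation}
Orthogonality gives
\begin{equation}\label{bessel}
\sum_Q\|(E_N-E_0)v\|_2^2\le N\|v\|_{L^2(S)}^2.
\end{equation}
For $v_Q=Tv$, it follows from (b), (c) with $j=N$, and \eqref{doob} that
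\begin{equation}\label{L2}
\|v^*\|_2\lesssim N2^{-c_0N}\|v\|_{L^2(S)}.
\end{equation}
Hence the terms $\av{T\bar f,\overline{g_Q}}$ contribute $O(|S|)$. We have shown that $|I_S|\lesssim N|S|$, using no property of $f,g$ other than \eqref{bar}.

\textbf{Step 2: proof of \eqref{largeN}.} Let $Z=\{n_S>\eps N\}$. By \eqref{tails}, $\overline{|f|\one_Z}\lesssim e^{-cN/\ma}$ and $\overline{|g|\one_Z}\lesssim e^{-cN/\mb}$. Step 1 therefore handles the parts of $I_S$ which involve $f\one_Z$ or $g\one_Z$. On $S\setminus Z$ we have $|f|,|g|\lesssim C_1^{\eps N}\le2^{c_0N/4}$. By \eqref{L2}, the remaining part is $O(N2^{-c_0N/2}|S|)$.

\textbf{Step 3: proof of \eqref{smallN}.} Choose an integer $m\sim\log(2N)$ with $N^22^{-c_0m/2}\le1$. By Step 1, the terms with $s\le m$ or $t\le m$ contribute $O(m|S|)$. From now on $m<s,t\le N$.

If $|v|\lesssim(|f|+|g|+1)\one_{X_s}$, then $E_s|v|\lesssim\one_{X_s}$, and (c) gives
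\begin{equation}\label{gain}
\|Tv\|_2+\|T^*v\|_2\lesssim2^{-c_0s}|X_s|^{1/2}.
\end{equation}
Together with \eqref{doob}--\eqref{bessel}, this yields
\[
\Big|\sum_Q\av{T\beta_s,\overline{g_Q}}\Big|+\Big|\sum_Q\av{T\bar f,\beta_s'}\Big|\lesssim N^{1/2}2^{-c_0s}|S|.
\]
The sum over $s>m$ is $O(|S|)$.

It remains to treat $\av{T\beta_s,\beta_t'}$. Put $f_s^r=f\one_{X_s\cap\{h_Q>\eps r\}}$ and $g_t^r=g_Q\one_{X_t\cap\{h_Q>\eps r\}}$. The sets involved are unions of cubes of depth $N$, and $E_N|f|+E_N|g|\lesssim C_1^{h_Q}$. Hence
\begin{equation}\label{low}
E_N|\beta_s-f_s^r|\lesssim2^{c_0r/4}\one_{X_s},\qquad E_N|\beta_t'-g_t^r|\lesssim2^{c_0r/4}\one_{X_t}.
\end{equation}
Now write
\begin{align*}
\av{T\beta_s,\beta_t'}={}&\av{Tf_s^N,g_t^s}+\av{T(f_s^t-f_s^N),g_t^N}\\
&+\av{Tf_s^N,\beta_t'-g_t^s}+\av{\beta_s-f_s^t,T^*g_t^N}+\av{T(\beta_s-f_s^N),\beta_t'-g_t^N}.
\end{align*}
By (a), the two terms on the first line sum to $O(\Lambda_S(f,g))$ and $O(\Lambda_S(g,f))$. Each term on the second line is $O(2^{-c_0m/2}|X_s|^{1/2}|X_t|^{1/2})$. For the first two of them this follows from (b), \eqref{gain} and \eqref{low}. For the last it follows from (b), (c) with $j=N$, and \eqref{low}. Summing over $Q$, $s$ and $t$ gives $O(N^22^{-c_0m/2}|S|)=O(|S|)$.
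\end{proof}

\subsection{A summation lemma}
Let $\cQ=\{Q:F(Q)\subset G(Q)\}$ and $\cQ'=\{Q:G(Q)\subset F(Q)\}$. Every cube belongs to one of these classes, and membership depends only on $\pi Q$. Write $\sigma_Q=\av\sigma_{\pi Q}$.

\begin{lemma}\label{sum}
Let $\theta_Q,c_Q$ $(Q\in\cQ)$, $H_F$ $(F\in\mathcal F)$, $t$ and $B$ be nonnegative numbers. Suppose that
\[
c_Q\sigma_Q^{p-1}\le t,\qquad\sum_{Q\subset S,\ F(Q)=F}\theta_Q|Q|\le H_F|S|,\qquad\sum_{G(Q)=G}H_{F(Q)}^{p'-1}\theta_Qc_Q|Q|\le B\,w(G)
\]
for all $Q\in\cQ$, $S\in\cS$, $F\in\mathcal F$ and $G\in\mathcal G$. Then
\begin{equation}\label{sumform}
\sum_{Q\in\cQ}\Phi_{F(Q)}\Gamma_{G(Q)}\,\theta_Qc_Q\sigma_Q|Q|\lesssim t^{1/p}B^{1/p'}.
\end{equation}
\end{lemma}

\begin{proof}
Fix $F$ and consider the cubes $Q\in\cQ$ with $F(Q)=F$. They all have $G(Q)=G(F)$. Let $Z_F=\sum\theta_Qc_Q|Q|$ and $\tau>0$. The cubes with $\sigma_Q>2^i\tau$ lie in disjoint stopping cubes of total measure at most $\sigma(F)/(2^i\tau)$. Separating the ranges $\sigma_Q\le\tau$ and $2^i\tau<\sigma_Q\le2^{i+1}\tau$, we obtain
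\[
\sum\theta_Qc_Q\sigma_Q|Q|\lesssim\tau Z_F+\sum_{i\ge0}t(2^i\tau)^{2-p}\,\frac{H_F\sigma(F)}{2^i\tau}\lesssim\tau Z_F+\tau^{1-p}\,tH_F\sigma(F).
\]
Optimizing in $\tau$ gives the bound $(t\sigma(F))^{1/p}(H_F^{p'-1}Z_F)^{1/p'}$. Multiply by $\Phi_F\Gamma_{G(F)}$ and sum over $F$, using H\"older's inequality and \eqref{principal}.
\end{proof}

As a first application take $\theta_S=1$ and $c_S=\av w_S$ on stopping cubes, and zero elsewhere. By \eqref{packing} we may take $t=CA$, $H_F=2$ and $B=C\mb$. Adding the symmetric estimate for $\cQ'$, we get
\begin{equation}\label{sparse}
\sum_Sm_S\lesssim A^{1/p}(\ma^{1/p}+\mb^{1/p'}).
\end{equation}

\subsection{Weighted estimate of the positive form}

\begin{proposition}\label{positive}
For every $N$,
\[
\sum_S\Lambda_S(f,g)\lesssim A^{1/p}e^{-cN/\ma}\Big(\ma^{1/p}\min\{N,\mb\}^{1/p'}+\mb^{1/p'}N^{\max\{1/p,1/2\}}\Big).
\]
\end{proposition}

\begin{proof}
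Let $\nu=|g|\,dx$. By \eqref{tails}, with $\varrho=e^{-cN/\ma}$,
\begin{equation}\label{start}
\Lambda_S(f,g)\lesssim\varrho f_S\sum_{Q\in\cC(S)}\sum_{s=1}^N\frac{|X_{Q,s}|}{|Q|}\,\nu(\{h_Q>\eps s\}).
\end{equation}

\textbf{Case 1: the cubes $S\in\cQ'$.} Put $\theta_S=\Lambda_S(f,g)/m_S$. By \eqref{tails} again, $\nu(\{h_Q>\eps s\})\lesssim e^{-cs/\mb}g_S^\circ|Q|$. Thus \eqref{start} gives $\theta_S\lesssim H:=\varrho\min\{N,\mb\}$. On the other hand, the definition of $\Lambda_S$ shows that
\[
\Lambda_S(f,g)\lesssim\frac{g_S^\circ}{N}\sum_{Q\in\cC(S)}\int|f|\,h_Q.
\]
Since $\sum_{Q\subset F}h_Q\le Nn_F$, \eqref{budget} gives $\sum_{F(S)=F}\theta_S\sigma(S)\lesssim\ma\,\sigma(F)$. Apply the symmetric version of Lemma~\ref{sum} with $c_S=\av\sigma_S$, $t=CA^{p'-1}$, $H_G=CH$ and $B=CH^{p-1}\ma$. It bounds the contribution of these cubes by $CA^{1/p}\ma^{1/p}H^{1/p'}$, which is the first term in the statement.

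\textbf{Case 2: the cubes $S\in\cQ$.} Let $P(Q)$ be the smallest cube containing $Q$ whose depth in $G(Q)$ is a multiple of $N$. All cubes between $Q$ and $P(Q)$ have the same $P$ and the same $G$. For $P=P(Q)$, let $\tilde h_P(y)$ count the stopping cubes which contain $y$ and have depth between $1$ and $2N$ in $P$. Then
\[
h_Q\le\tilde h_{P(Q)}\le2N,\qquad\sum_{P:\ G(P)=G}\tilde h_P\le2n_G,
\]
where $P$ runs over the cubes of the form $P(Q)$.

For $0<\delta<1$, let $H(Q)$ be the largest $H\in\{1,2,4,\dots,2N\}$ for which some cube $Q'$ with $Q\subset Q'\subset P(Q)$ satisfies
\[
\nu(Q'\cap\{\tilde h_{P(Q)}\ge H\})>\delta\,\nu(Q').
\]
Put $H(Q)=0$ if there is no such $H$. Among cubes with the same $P$, passing to a subcube can only increase $H(Q)$. If $\nu(\{h_Q>\eps s\})>\delta\nu(Q)$, then $\eps s<2H(Q)$. Therefore
\[
\nu(\{h_Q>\eps s\})\le\nu(Q)\int_0^1\one_{\{\eps s<2H(Q)\}}\,d\delta.
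\]
Set
\[
\theta_Q=\sum_{s:\ \eps s<2H(Q)}\frac{|X_{Q,s}|}{|Q|}\le1,\qquad c_Q=\frac{\av{|g|}_Q}{\Gamma_{G(Q)}}\lesssim\av w_{\pi Q},
\]
and let $W_\delta$ be the left side of \eqref{sumform} for these numbers. By \eqref{start}, the contribution of Case 2 is at most $C\varrho\int_0^1W_\delta\,d\delta$. So it suffices to prove
\begin{equation}\label{goal}
W_\delta\lesssim A^{1/p}(\mb/\delta)^{1/p'}N^{\max\{1/p,1/2\}}.
\end{equation}

We need two counting estimates. First, among cubes with $H(Q)=H$, a given stopping cube is counted in $\theta_Q$ at most $2H/\eps$ times. By \eqref{packing}, for every cube $R$,
\begin{equation}\label{count1}
\sum_{Q\subset R,\ H(Q)=H}\theta_Q|Q|\lesssim H|R|.
\end{equation}
Second, let $U_{P,H}$ be the union of the cubes with $P(Q)=P$ and $H(Q)=H\ge1$. Passing to maximal cubes $Q'$ shows that $\nu(U_{P,H})\le\delta^{-1}\nu(\{\tilde h_P\ge H\})$. By \eqref{budget},
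\begin{equation}\label{count2}
\sum_{P:\ G(P)=G}\ \sum_HH\,\nu(U_{P,H})\le\frac4\delta\int|g|\,n_G\lesssim\frac\mb\delta\,\Gamma_Gw(G).
\end{equation}
The cubes with a given $P$ occupy $N$ levels. Hence
\begin{equation}\label{count3}
\sum_{G(Q)=G}H(Q)\,c_Q|Q|\lesssim\frac{N\mb}\delta\,w(G).
\end{equation}

\textbf{Case 2.1: $p\ne2$.} Keep only the cubes with $H(Q)=H$. By \eqref{count1}, their sum $\sum\theta_Qc_Q|Q|$ over $\cC(S)$ is $O(Hw(S))$. Together with \eqref{packing} and \eqref{count3}, this gives
\[
\sum_{G(Q)=G,\ H(Q)=H}\theta_Qc_Q|Q|\lesssim\min\{H,N/H\}\,\frac\mb\delta\,w(G).
\]
Lemma~\ref{sum}, with $t=CA$ and $H_F=CH$, yields
\[
W_\delta\lesssim A^{1/p}(\mb/\delta)^{1/p'}\sum_{H\le2N}H^{1/p}\min\{H,N/H\}^{1/p'}.
\]
The terms decay geometrically away from $H\sim N^{1/2}$ if $p>2$, and away from $H\sim N$ if $p<2$. This proves \eqref{goal}.

\textbf{Case 2.2: $p=2$.} Here the last sum would lose a factor $\log N$, so we argue differently. Fix a dyadic number $t\lesssim A$ and keep only the cubes $Q\in\cQ$ with $t/2<c_Q\sigma_Q\le t$ and $H(Q)\ge1$. We show that they contribute $O((tN\mb/\delta)^{1/2})$. Summing over $t$ then gives \eqref{goal}.

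For a retained cube $Q$, let $R(Q)$ be the largest retained cube containing $Q$ which has the same $P$ and the same $H$.

Consider first the cubes with $F(Q)\subsetneq R(Q)$. The cube $F(Q)$ lies between $Q$ and $R(Q)$, so monotonicity forces $H(Q)=H(F(Q))$. We can therefore apply Lemma~\ref{sum} to all these cubes at once, with $H_F=CH(F)$. By \eqref{count1} and \eqref{count3} its hypotheses hold with $B=CN\mb/\delta$. This gives the required bound.

For the remaining cubes, $R=R(Q)$ satisfies $Q\subset R\subset F(Q)$. Hence $F(R)=F(Q)$, $G(R)=G(Q)$ and $c_Q\sigma_Q\le2c_R\sigma_R$. At the cost of a factor $2$, we may replace all remaining cubes with $R(Q)=R$ by the single cube $R$, with coefficient
\[
\theta_R'=\frac1{|R|}\sum_{Q\text{ remaining},\ R(Q)=R}\theta_Q|Q|.
\]
Fix $H$ and consider the cubes $R$ with $H(R)=H$. By \eqref{count1}, $\theta_R'\lesssim H$ and $\sum_{R\subset S}\theta_R'|R|\lesssim H|S|$. Those with the same $P$ are disjoint subsets of $U_{P,H}$. So \eqref{count2} gives
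\[
\sum_{G(R)=G}H\theta_R'c_R|R|\lesssim H^2\sum_{G(R)=G}\frac{\nu(R)}{\Gamma_G}\lesssim\frac{H\mb}\delta\,w(G).
\]
By Lemma~\ref{sum}, these cubes contribute $O((tH\mb/\delta)^{1/2})$. The sum over dyadic $H\le2N$ is $O((tN\mb/\delta)^{1/2})$, as required.
\end{proof}

\subsection{Proof of Theorem \ref{main1}}
In \eqref{form}, use \eqref{largeN} for $N>(\ma+\mb)^2$ and \eqref{smallN} for the other $N$. Then apply \eqref{sparse}, Proposition~\ref{positive} and its symmetric version. Summing over dyadic $N$ bounds \eqref{form} by a constant times
\begin{equation}\label{final}
A^{1/p}\Big(\ma^{\max\{1/p,1/2\}}\mb^{\max\{1/p',1/2\}}+\ma^{1/p}\mb^{1/p'}\Big|\log\frac\ma\mb\Big|+(\ma^{1/p}+\mb^{1/p'})\log^2(\ma+\mb)\Big).
\end{equation}
This expression and both asserted bounds are invariant under the symmetry, so we may assume $p\ge2$ when comparing them.

First take $\ma=2[\sigma]_{A_\infty}$ and $\mb=2[w]_{A_\infty}$. Each of the three terms is then $O(\{w\}_{A_p}(w)_{A_p}^{1/2})$. For the middle term we use $\ma^{1/p}|\log(\ma/\mb)|\lesssim(\ma+\mb)^{1/2}$. This holds unless $p=2$ and $\ma>\mb$, and in that case $\mb^{1/2}\log(\ma/\mb)\lesssim\ma^{1/2}$.

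Next take $\ma=CA^{1/(p-1)}$ and $\mb=CA$, as \eqref{known} allows. The first term is $O(A^{\kappa(p)})$ and the third is $O(A\log^2(2A))$. The second vanishes if $p=2$. If $p>2$, it is $O(A^{1+1/(p(p-1))}\log(2A))=O(A^{\kappa(p)})$. \qed

\section{Weighted lower bound}

In this section $N$ is any large integer.

\subsection{The kernel}
Put $r=2^{-N}$ and $\delta=r^{2\QQ+1}$. Let $x_1,\dots,x_L$ be a maximal $20r$-separated subset of $B(0,1/2)$, so that $L\sim r^{-\QQ}$. Choose $y_i$ with $d(x_i,y_i)=4r$. The $2L$ \emph{centres} $x_i,y_i$ are $4r$-separated. At least $cr^{-\QQ}$ of the $y_j$ lie in $B(0,1/4)$, and for each of these
\begin{equation}\label{log}
\sum_i\frac{r^\QQ}{d(x_i,y_j)^\QQ}\gtrsim\int_{B(0,1/2)}\frac{dx}{(r+d(x,y_j))^\QQ}\gtrsim N.
\end{equation}

Let $U_N\subset\Sigma$ be the set of directions $\rho(x^{-1}y)^{-1}\circ(x^{-1}y)$, where $x$ and $y$ lie in the balls of radius $\delta r$ about two different centres. Fix the two centres and dilate their distance to $1$. By \eqref{metrics}, the points $x^{-1}y$ then lie within Euclidean distance $O(\delta)$ of one point of norm $1$. Inside $\{1\le\rho\le2\}$, their dilation orbits stay within $O(\delta)$ of a curve of bounded length. These orbits thus fill a volume $O(\delta^{n-1})=O(\delta)$. Hence $U_N$ has measure $O(L^2\delta)=O(2^{-N})$.

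Fix $N_0$ so large that $U=\bigcup_{N\ge N_0}U_N$ has at most half the measure of $\Sigma$. Define $\Omega=1$ on $U$. On $\Sigma\setminus U$, let $\Omega$ be the constant in $[-1,0)$ which makes the mean zero.

\subsection{The weight}
Let $1<p\le2$, $B_0=B(0,1)$, and
\[
a=N^{1/(p-1)}\ge N,\qquad\beta=\frac N{2a}\le\frac12,\qquad\mu=\frac{1-\beta}{L(\delta r)^\QQ}\sim\delta^{-\QQ}.
\]
The similarity $\Psi_i(z)=x_i((\delta r)\circ z)$ maps $B_0$ onto $B(x_i,\delta r)$. We define $w$ and $\sigma=w^{1-p'}$ almost everywhere by the rules
\begin{align*}
w(z)&=\max\big\{1,\ N^{-1}(d(z,y_j)/r)^{-\QQ+1/N}\big\}&&\text{if }z\in B(y_j,r),\\
\sigma(z)&=(d(z,x_i)/r)^{-\QQ}&&\text{if }\delta r\le d(z,x_i)<r,\\
\sigma(\Psi_iz)&=\mu\,\sigma(z)&&\text{if }z\in B_0,
\end{align*}
and $w=\sigma=1$ outside the balls of radius $r$ about the centres.

The set $B_0\setminus\bigcup_i\Psi_iB_0$ has $\sigma$-measure $\sim N$ and $w$-measure $\sim1$. Passing from a set $D\subset B_0$ to $\bigcup_i\Psi_iD$ multiplies its $\sigma$-measure by $1-\beta$ and its $w$-measure by $(1-\beta)\mu^{-p}$. Therefore
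\begin{equation}\label{masses}
\sigma(B_0)\sim a,\quad w(B_0)\sim1,\quad\sigma(\Psi_iB_0)\sim\sigma(B(x_i,r))\sim ar^\QQ,\quad w(B(x_i,r))+w(B(y_i,r))\lesssim r^\QQ.
\end{equation}

\begin{lemma}
$[w]_{A_p}\sim N$.
\end{lemma}

\begin{proof}
The ball $B_0$ gives the lower bound, since $a^{p-1}=N$. Let $B=B(z,t)$. If $B\subset\Psi_iB_0$, replacing $B$ by $\Psi_i^{-1}B$ does not change $\av w_B\av\sigma_B^{p-1}$. After finitely many such steps we may assume that $B$ lies in no $\Psi_iB_0$.

If $t\ge r/10$, then $B$ meets $O((t/r)^\QQ)$ of the balls of radius $r$ about the centres. By \eqref{masses}, $\av w_B\lesssim1$ and $\av\sigma_B\lesssim a$, which suffices.

If $t<r/10$, then $B$ meets at most one of these balls. If it meets none, then $w=1$ on $B$. If it meets $B(y_j,r)$, the first rule holds on all of $B$. That rule defines the maximum of two $A_1$ weights with constants $O(N)$, so the required bound follows.

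Finally suppose that $B$ meets $B(x_i,r)$, and put $R=d(z,x_i)+t\in(\delta r,2r)$. If $t\le R/10$, then $d(\cdot,x_i)\in[0.8R,R]$ on $B$. Since $\sigma=1$ on $B_0\setminus B(0,0.8)$, we get $\sigma\sim(R/r)^{-\QQ}$ on $B$, and the product is $O(1)$. If $t>R/10$, we compare $B$ with $B(x_i,R)$. By \eqref{masses} and $\av w_{\Psi_iB_0}\sim\delta^{\QQ(p-1)}$,
\[
\av\sigma_B\lesssim a(r/R)^\QQ,\qquad\av w_B\lesssim(R/r)^{\QQ(p-1)}.
\]
Again $\av w_B\av\sigma_B^{p-1}\lesssim N$.
\end{proof}

\subsection{Proof of Theorem \ref{main2}}
Let first $p\le2$. For a word $I=i_1\dots i_k$ put $\Psi_I=\Psi_{i_1}\cdots\Psi_{i_k}$. With $k_0=\lceil1/\beta\rceil$, set
\[
X=\bigcup_{|I|=k_0}\Psi_IB_0,\qquad Y_0=\bigcup_{y_j\in B(0,1/4)}B(y_j,\delta r),\qquad Y_k=\bigcup_{|I|=k}\Psi_IY_0,\qquad Y=\bigcup_{k<k_0}Y_k.
\]
The $Y_k$ are disjoint. Since $\delta^{1/N}$ is a constant, $w(Y_0)\sim1$, and so $w(Y_k)\sim\mu^{-kp}$ for $k<k_0$. Here and below we use $(1-\beta)^{k_0}\sim1$.

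Let $x\in X$ and $y\in Y$. Removing the common initial part of their words takes them into the balls of radius $\delta r$ about two different centres. This changes $x^{-1}y$ only by a dilation. Hence $X$ and $Y$ are a positive distance apart, and
\begin{equation}\label{one}
\Omega(x^{-1}y)=\Omega(y^{-1}x)=1\qquad(x\in X,\ y\in Y).
\end{equation}
For $|I|=k<k_0$ we have $\sigma(X\cap\Psi_I\Psi_iB_0)\sim\mu^k(\delta r)^{k\QQ}ar^\QQ$. If $y\in\Psi_IB(y_j,\delta r)$, its distance to the points of this set is $\sim(\delta r)^kd(x_i,y_j)$. By \eqref{log} and \eqref{one}, the function $f=\sigma\one_X$ satisfies $T_{\Omega,0}f\gtrsim\mu^kaN$ on $Y_k$. Consequently
\[
\int_Y|T_{\Omega,0}f|^pw\gtrsim k_0(aN)^p\gtrsim a^{p+1}N^{p-1}=a^2N^p,\qquad\int|f|^pw=\sigma(X)\lesssim a.
\]
The operator norm is thus at least $cNa^{1/p}=cN^{1+1/(p(p-1))}$.

We have in fact bounded from below the norm of the positive operator with kernel $d(x,y)^{-\QQ}\one_X(x)\one_Y(y)$. By \eqref{one}, its transpose has a kernel comparable to that of $\one_XT_{\Omega,0}\one_Y$. For $p>2$, let $v$ be the weight constructed for the exponent $p'$, and put $w=v^{1-p}$. Then $[w]_{A_p}\sim N^{p-1}$, and duality gives
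\[
\|T_{\Omega,0}\|_{L^p(w)\to L^p(w)}\gtrsim N^{1+\frac1{p'(p'-1)}}\sim[w]_{A_p}^{1+\frac1{p(p-1)}}.
\]
This proves Theorem~\ref{main2}. \qed

\section{Operators of positive order}

We now prove Theorem~\ref{main3}. Let $\|\Omega\|_{L^q(\Sigma)}=1$ and $g=\mathcal L^{\alpha/2}f$. Then $f=g*R_\alpha$, where $R_\alpha$ is smooth away from $0$ and homogeneous of degree $\alpha-\QQ$ \cite{Fo}. As in \cite{CFL}, we move $R_\alpha$ onto the kernel. For $1\le t\le\Theta$ put
\[
K^t=\Omega\rho^{-\QQ-\alpha}\one_{\{t<\rho\le\Theta\}},\qquad\psi^t(x)=R_\alpha*K^t(x)=\int R_\alpha(xz^{-1})K^t(z)\,dz.
\]
By homogeneity, the truncation of $T_{\Omega,\alpha}f$ at radius $t\Theta^{l-1}$ is $g*\psi^t_{l-1}+\sum_{k\ge l}g*\psi^1_k$. We claim that $\psi^t$ satisfies the hypotheses of Lemma~\ref{smooth} uniformly in $t$. Then $T^\#_{\Omega,\alpha}f\lesssim Mg+(\psi^1)^\#g$, and the theorem follows.

\textbf{Bounded $x$.} For $s\lesssim1$, the set $W=\{z:\|xz^{-1}\|<s\}$ has measure $O(s^\QQ)$ and Euclidean diameter $O(s)$. Since $\max\{1,\rho\}$ is Lipschitz, polar coordinates give $\|K^t\one_W\|_q\lesssim s^{1/q}$. By H\"older's inequality,
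\[
\int_W|K^t|\lesssim s^{\QQ-(\QQ-1)/q}.
\]
Choose $0<\gamma_0<\min\{1,\alpha-(\QQ-1)/q\}$. Summing over dyadic $s$ gives $\int\|xz^{-1}\|^{\alpha-\QQ-\gamma_0}|K^t(z)|\,dz\lesssim1$. Since
\[
|R_\alpha(hv)-R_\alpha(v)|\lesssim\|h\|^{\gamma_0}\big(\|v\|^{\alpha-\QQ-\gamma_0}+\|hv\|^{\alpha-\QQ-\gamma_0}\big),
\]
the function $\psi^t$ is bounded and H\"older continuous on bounded sets. By \eqref{metrics}, \eqref{molecule} holds there for $\gamma\le\gamma_0/a_n$.

\textbf{Large $x$.} If $Z$ is smooth near $0$, then for large $\lambda$
\begin{equation}\label{taylor}
\int Z(\lambda^{-1}\circ z)K^t(z)\,dz=O(\lambda^{-\lfloor\alpha\rfloor-1}),
\end{equation}
with a constant controlled by finitely many derivatives of $Z$. Indeed, the Taylor monomials of homogeneous degree at most $\lfloor\alpha\rfloor$ integrate to zero, and the $a_j$ are integers. Take $\lambda=\|x\|$, $x'=\lambda^{-1}\circ x$ and $Z(v)=R_\alpha(x'v^{-1})$. This gives
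\[
|\psi^t(x)|\lesssim\|x\|^{-\QQ-(\lfloor\alpha\rfloor+1-\alpha)}.
\]
Replacing $x$ by $xh$ or $hx$, with $\|h\|\le1$ and the same $\lambda$, changes $Z$ and its derivatives by $O(\|h\|)$. So \eqref{molecule} also holds for large $x$, provided $2\gamma\le\lfloor\alpha\rfloor+1-\alpha$.

\textbf{Mean zero.} Let $\zeta\in C_c^\infty$ equal $1$ near $0$, and put $Z(v)=\int R_\alpha(x)\zeta(xv)\,dx$. By \eqref{taylor},
\[
\int\psi^t(x)\zeta(\lambda^{-1}\circ x)\,dx=\lambda^\alpha\int Z(\lambda^{-1}\circ z)K^t(z)\,dz\longrightarrow0\qquad(\lambda\to\infty).
\]
Since $\psi^t$ is integrable, $\int\psi^t=0$. This proves the claim and Theorem~\ref{main3}. \qed

\end{document}
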